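\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\F}{\mathfrak{F}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathrm{e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\D}{\mathrm{d}}
\newcommand{\ad}{\mathrm{ad}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\title{Adiabatic theorem in the thermodynamic limit:\\ Interacting systems with impurity states\\ at the Fermi energy}
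\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a super-adiabatic theorem for weakly interacting lattice fermions with a small positive density of strong impurities. These systems need not have a spectral gap, not even in the bulk. The perturbation may be a constant electric field of strength $\eps$ that is switched on over times up to $\eps^{-N}$, for any $N$. It follows that Kubo's formula holds uniformly in the switching rate. In two dimensions the Hall conductivity, defined through the actual time evolution, equals the quantised value of the clean insulator to any order in $\eps$ if the switching is slow enough. For the limit $\eps\to0$ at fixed impurity density we assume that the interaction contains a very weak random many-body term.
\end{abstract}

\section{Introduction}

We prove an adiabatic theorem for interacting fermions on $\Z^d$ whose ground state is not protected by a spectral gap. The system consists of a band insulator, a weak short range interaction, and a positive density of impurities whose levels may fill the band gap.

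The motivation is the quantum Hall effect. The plateaus occur while the Fermi energy moves through localised states, so there is no gap. Moreover, in experiments the switching rate $\eta$ is much smaller than the field strength $\eps$, whereas Kubo's formula is derived by letting $\eps\to0$ first. A justification of the formula \cite{Simon} should therefore allow for interactions, for states at the Fermi energy, and for $\eta\ll\eps$ at the same time.

Let $\rho^{\eps,\eta}_t$ be the state that evolves from the ground state $\omega$ when $\eps V$ is switched on during the macroscopic time interval $[0,1]$. Here $V$ may be the potential of a constant field. We show that, for almost every disorder configuration, every $N$ and $\eps^N\le\eta\le\eps^{1/N}$, this state follows a non-equilibrium almost-stationary state (NEASS) up to $O(\eps^N)$. In particular, for local gauge invariant $A$, $t\in[1,2]$ and every $\delta>0$,
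\begin{equation}\label{intro1}
\rho^{\eps,\eta}_t(A)=\omega(A)+\eps\,\chi(A)+O(\eps^{2-\delta}),
\end{equation}
where $\chi$ is given by Kubo's formula. For $d=2$ the Hall current density, averaged over space and over $t\in[1,2]$, satisfies
\begin{equation}\label{intro2}
j^{\eps,\eta}/\eps=\sigma_P+O(\eta\,\eps^{-1-\delta}),
\end{equation}
where $2\pi\sigma_P$ is the Chern number of the clean insulator. For $\eta=\eps^N$ the error is of order $\eps^{N-1-\delta}$.

The adiabatic theorem for extended interacting systems is due to Bachmann, De~Roeck and Fraas \cite{BDF}. Teufel \cite{Teufel} introduced the NEASS for perturbations that close the gap, Henheik and Teufel \cite{HT} showed that a gap in the bulk suffices, and Becker, Teufel and Wesle \cite{BTW} removed the assumption that the ground state is unique. Exact linearity of the Hall response was shown in \cite{BDFL,WMMMT}. All these results need a gap for the unperturbed system, and the case of a mobility gap is singled out as open in the review \cite{HTrev}. For non-interacting particles in a mobility gap, Kubo's formula was evaluated in \cite{BES,AG,BGKS}, and De~Roeck, Elgart and Fraas \cite{DEF} justified it for a potential step and a time-averaged current with $\eta\ll\eps$. For interacting particles, Hastings \cite{Hastings} derived quantisation of the Hall conductance from a postulated many-body mobility gap. We know of no earlier proof of \eqref{intro1} or \eqref{intro2} for an interacting system with states at the Fermi energy.

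The difficulty is that the adiabatic approximation must be expected to fail at many places. The light cone of an observable has radius $1/\eta$, and it contains many impurity clusters whose excitation energies are smaller than $\eps$. The field can excite them, and we have no control of what happens inside. With interactions this energy could be converted into mobile excitations, which the field would then accelerate. Our main step shows that this does not happen. The wave function of each such cluster has small time derivatives of \emph{every} order, and a many-body Agmon estimate turns this into confinement up to $O(\eps^\infty)$. The clusters thus decouple from each other and from the rest, which follows the NEASS. Treating resonant regions separately is in the spirit of the local adiabatic theorem of \cite{DEF}.

The other ingredient is a normal form in which all clusters with larger excitation energies have been absorbed into the vacuum. It is obtained by a multiscale analysis in the tradition of \cite{FS,DK,Klein,Imbrie}. Interactions whose terms annihilate the vacuum are used as in the stability proofs \cite{BHM,DS}. Stacking the insulator with one of opposite Chern number is a known device, cf.\ \cite{HastingsFree}. The concavity argument in our Wegner estimate follows an idea of \cite{AW}.

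The interaction has to be weak, the impurities dilute, and the unperturbed Hamiltonian time-independent. To exclude accidental many-body degeneracies at all scales we add a random interaction of strength $\kappa$, which may be as small as $\exp(-p^{-c})$ for impurity density $p$. For $\kappa=0$ we prove \eqref{intro2} only for fields $\eps\ge\exp(-p^{-c})$.

Section~\ref{sec2} describes the setting. Sections~\ref{sec3} and~\ref{sec4} state the adiabatic theorem and the result on the Hall current, and Section~\ref{sec5} contains their proofs. Four appendices contain the locality estimates, the inversion of the Liouvillian, the multiscale analysis, and a proof that the gap is really absent in an example.

\section{The mathematical framework}\label{sec2}

\subsection{Observables and interactions}
Distances on $\Z^d$ and $\R^d$ refer to the maximum norm. We write $\Lambda_n(x)$ for the cube of radius $n$ around $x$, $\Lambda_n:=\Lambda_n(0)$, and $X_s:=\{y\in\Z^d:\dist(y,X)\le s\}$. Let $\A$ be the CAR algebra over $\ell^2(\Z^d;\mathbb C^q)$, $\A_X$ the subalgebra of a set $X$, $\sE_X$ the tracial conditional expectation onto it \cite{AM}, and $n_x$ the number operator at $x$.

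An \emph{interaction} $\Phi$ assigns to each finite set $X$ a self-adjoint gauge invariant element $\Phi(X)\in\A_X$. We set
\[
\|\Phi\|_m:=\sup_x\sum_{X\ni x}\E^{m\diam X}\|\Phi(X)\|,\qquad \cL_\Phi A:=\sum_X[\Phi(X),A],\qquad \Phi_\Lambda:=\sum_{X\subset\Lambda}\Phi(X).
\]
The commutator of two interactions has the terms $[\Phi(X),\Psi(X')]$, assigned to $X\cup X'$. An equation between interactions means that both sides have the same Liouvillian $\cL$. A \emph{Lipschitz potential} is $V_v=\sum_xv(x)n_x$ with $|v(x)-v(y)|\le|x-y|$. A state $\omega$ is a \emph{ground state} of $\Phi$ if $\omega(A^*\cL_\Phi A)\ge0$ on the domain of $\cL_\Phi$. Ground states always exist \cite{BR}.

\subsection{The model}
The unperturbed Hamiltonian is
\begin{equation}\label{model}
H=\D\Gamma(h)+W+\sum_{x\in\cD}Y_x+\kappa\,\Xi .
\end{equation}
\textbf{Assumptions on the interactions.}
\begin{itemize}
\item[(I1)] The one-body operator $h$ is self-adjoint, satisfies $\|h_{xy}\|\le c_0\E^{-2|x-y|}$, and has no spectrum in $(-g,g)$. Let $P:=\mathbf 1(h<0)$.
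\item[(I2)] $\|W\|_1\le\lambda_0$ and $0\le\kappa\le\lambda_0$.
\item[(I3)] The set $\cD$ of impurities is random, with $\mathbb P(F\subset\cD)\le p^{|F|}$ for all finite $F$. The $Y_x\in\A_{\{x\}}$ are random, self-adjoint and gauge invariant, with $\|Y_x\|\le c_0$.
\item[(I4)] $\Xi(X)=\E^{-a|X|}\sum_i\xi_{X,i}\,e_{X,i}$ for connected $X$, and $\Xi(X)=0$ otherwise. The $\xi_{X,i}$ are uniform on $[-1,1]$ and independent of each other and of $(\cD,Y)$.
\end{itemize}
In (I4), $e_{X,i}$ runs through the basis $|\sigma\rangle\langle\sigma|$, $|\sigma\rangle\langle\sigma'|+\mathrm{h.c.}$, $\I|\sigma\rangle\langle\sigma'|+\mathrm{h.c.}$ of the gauge invariant part of $\A_X$, where $\sigma\ne\sigma'$ are occupation configurations with equal particle number. The constant $a$ is so large that $\sum_{X\ni x,|X|>n}\E^{\diam X}\|\Xi(X)\|\le\E^{-n}$ for all $n\ge0$.

The constant $\lambda_0>0$ is chosen in the proof. It depends only on $d,q,c_0,g,a$, as do the generic constants $C$ unless stated otherwise. The exponent $C_*$ below depends only on $d$. Note that the impurities need not be weak.

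\section{The adiabatic theorem for systems without a gap}\label{sec3}

Let $V=V_v+H_1$ with a Lipschitz potential $V_v$ and $\|H_1\|_1\le1$. Let $f$ be smooth with $f(t)=0$ for $t\le0$ and $f(t)=1$ for $t\ge1$. The time evolution generated by $\eta^{-1}(H+\eps f(t)V)$ exists \cite{BP,HT}. Applied to a ground state $\omega$ of $H$, it gives states with
\[
\eta\,\partial_t\rho^{\eps,\eta}_t(A)=\rho^{\eps,\eta}_t\big(\I\cL_{H+\eps f(t)V}A\big),\qquad\rho^{\eps,\eta}_0=\omega .
\]

\begin{thm}[Adiabatic theorem without a gap]\label{thm1}
Assume (I1)--(I4), $\kappa>0$ and $p\le(\log1/\kappa)^{-C_*}$. Almost surely $H$ has only one ground state $\omega$, and for all $V$, $f$ and $N\ge2$ there are states $\Pi^{\eps,\eta}_t$ with the following properties. Here $A$ is any local gauge invariant observable, and the constants depend on $A$, $f$, $N$ and the disorder.
\begin{enumerate}
\item They \textbf{follow the time evolution}: for $t\in[0,2]$, $\eps\in(0,1]$ and $\eps^N\le\eta\le\eps^{1/N}$,
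\[
\big|\rho^{\eps,\eta}_t(A)-\Pi^{\eps,\eta}_t(A)\big|\le C\eps^N .
\]
\item They are \textbf{local in time}: $\Pi_t^{\eps,\eta}$ depends on $f$ only through $f$ and its derivatives at~$t$.
\item They are \textbf{stationary} after the switching: for $t\ge1$, $\Pi^{\eps,\eta}_t=\Pi^\eps$ is independent of $t$, $\eta$ and $f$.
\item They obey \textbf{Kubo's formula}: $\Pi^\eps(A)=\omega(A)+\eps\chi(A)+O(\eps^{2-\delta})$ for every $\delta>0$, where
\begin{equation}\label{kubo}
\chi(A)=\lim_{\eta\to0}\frac1\eta\int_0^1f(s)\,\omega\big(\I\cL_V\,\E^{\I(1-s)\cL_H/\eta}A\big)\,\D s .
\end{equation}
\end{enumerate}
\end{thm}

Some genericity assumption is needed here. For $\kappa=0$, (I1)--(I3) allow a decoupled level exactly at the Fermi energy, and then the ground state is not unique.

A typical example is an insulator with donors. Let $h=h_0\oplus1$ be periodic, where the second summand acts on an additional orbital with index $0$. Let $W$ be a translation invariant density--density interaction, let $\cD$ be Bernoulli with $p>0$, and let
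\[
Y_x=-u_x\,a^*_{x,0}a_{x,0}+z_x\,(a^*_{x,0}a_{x,1}+a^*_{x,1}a_{x,0}),
\]
with independent $u_x$ and $z_x$, uniform on $[0,2]$ and $[-1,1]$ respectively. The following is proved in Appendix~\ref{appD}.

\begin{prop}[Absence of a gap]\label{nogap}
In this example, under the assumptions of Theorem~\ref{thm1}, the GNS Hamiltonian of $\omega$ almost surely has no spectral gap above zero.
\end{prop}

\section{The Hall current}\label{sec4}

Let $d=2$ and let $h$ be periodic. With the position operators $X_1,X_2$ and the trace per unit area $\tau$, set
\[
\sigma_P:=-\I\,\tau\big(P\,[[P,X_1],[P,X_2]]\big).
\]
Then $2\pi\sigma_P$ is an integer, the Chern number of $P$ \cite{BES}. We apply the constant field $V=V_{x_2}$. The current in direction $1$ is the interaction $J=\I[H,V_{x_1}]$, and the current density measured after the switching is
\[
j^{\eps,\eta}_n:=\frac1{|\Lambda_n|}\int_1^2\rho^{\eps,\eta}_t(J_{\Lambda_n})\,\D t .
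\]

\begin{thm}[Quantised Hall conductivity]\label{thm2}
Assume (I1)--(I4). For all $N\ge2$ and $\delta>0$ there is a constant $C$, which depends also on $h$ and $f$ but not on $\kappa$ and $p$, such that the following holds. If $0<\eps\le\frac12$, $\eps^N\le\eta\le\eps^{1/N}$ and $p\le(\log1/\max\{\kappa,\eps\})^{-C_*}$, then for every measurable choice of the initial ground state
\[
\limsup_{n\to\infty}\ \mathbb E\,\big|\,j_n^{\eps,\eta}/\eps-\sigma_P\big|\le C\,\eta\,\eps^{-1-\delta}.
\]
\end{thm}

For $\kappa>0$ and $p\le(\log1/\kappa)^{-C_*}$ the theorem applies to all small $\eps$. For $\kappa=0$ it applies to arbitrary impurities as long as $\eps\ge\exp(-p^{-1/C_*})$. Replacing $h$ by $h-\mu$ with $|\mu|\le g/2$ does not change $P$. So the conductivity stays the same while the Fermi energy moves through the impurity levels.

\section{Proofs of the main results}\label{sec5}

\subsection{The normal form}

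We add a second, uncoupled copy of the one-body space, with Hamiltonian $\D\Gamma(2P-1)$. Its ground state $\omega'$ is quasi-free with density matrix $1-P$. Let $\hat\A$ be the doubled algebra and $\hat H$ the total Hamiltonian. If $\omega$ is a ground state of $H$, then $\omega\otimes\omega'$ is one of $\hat H$. From now on $n_x$ and $V_v$ refer to both copies.

We represent $\hat\A$ on Fock space, with generators $b_{x,i}$ and vacuum $\Omega$. Let $Q_X$ project onto the vectors with at least one particle in $X$, and $Q_x:=Q_{\{x\}}$. Let $\sP_X$ project onto the space $\F_X$ of vectors without particles outside $X$. For finite $X$ we identify $\hat\A_X$ with the operators on $\F_X$.

A \emph{frame} is an automorphism of $\hat\A$ that maps the gauge group to the group generated by $\sum_x\tilde n_x$, where $\tilde n_x=\sum_i\pm b^*_{x,i}b_{x,i}$ with signs that depend on the frame. In a frame, interactions are required to be invariant under this group, and we call such operators \emph{neutral}. We put $\tilde V_v:=\sum_xv(x)\tilde n_x$.

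An even self-adjoint $A\in\hat\A_X$ is \emph{reduced} if $A\Omega=0$. Then $A=Q_XAQ_X$, and so $\pm A\le\|A\|\sum_{x\in X}Q_x$. An interaction $Z$ with reduced terms defines an operator on Fock space, which we also call $Z$.

\begin{defi}
An automorphism $\alpha$ is \emph{$(m,\Gamma)$-local} if
\[
\|(1-\sE_{X_s})\alpha^{\pm1}(A)\|\le|X|\,\E^{\Gamma-ms}\|A\|\qquad\text{for all } A\in\hat\A_X,\ s\ge0 .
\]
A reduced interaction $Z$ is \emph{$(m,\Gamma)$-regular} if $\|Z\|_m\le\E^\Gamma$ and there are $w:\Z^d\to[\E^{-\Gamma},1]$ and $\pi:\Z^d\to\R^d$ with $|\pi(x)-x|\le\Gamma/m$ such that
\begin{equation}\label{regular}
Z\ge\sum_xw(x)Q_x,\qquad\sum_{X\ni x}\|Z(X)\|\big(\E^{m\diam\pi(X)}-1\big)\le\frac{w(x)}{20}\quad\text{for all }x.
\end{equation}
\end{defi}

The weight $w$ is a local gap, and $\pi$ collapses to points the regions in which $w$ is small. As a result, decay rates will be of order $m$ and not of order $\E^{-\Gamma}$. We always have $m\le1$, and for regular interactions $\Gamma\ge1+\log(1/m)$. Both properties persist when $m$ is decreased or $\Gamma$ is increased.

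\begin{prop}[Normal form]\label{normal}
There are $k,\nu\ge1$ depending only on $d$, with $\nu\ge7d$, and a large $L_0$ such that the following holds with
\[
L_j:=L_0^{(3/2)^j},\qquad m_j:=L_{j-k}^{-1/100},\qquad\Gamma_j:=L_j^{0.8}.
\]
For each $j\ge0$ there are a random set $\cD_j\subset\cD$ and an $(m_j,\Gamma_j)$-local frame $\alpha_j$ such that:
\begin{itemize}
\item[(a)] $\alpha_j(\hat H)=Z_j+Y^{(j)}+V^{(j)}$. Here $Z_j$ is $(m_j,\Gamma_j)$-regular, every term of $Y^{(j)}$ meets $\cD_j$, $\|Y^{(j)}\|_{m_j/4}\le\E^{2\Gamma_j}$, and $\|V^{(j)}\|_{m_j/4}\le\exp(-L_j^{1.3}/2)$.
\item[(b)] $\alpha_j(V_v)=\tilde V_v+K_j(v)$ with $\|K_j(v)\|_{m_j}\le\E^{\Gamma_j}$ for every Lipschitz potential.
\item[(c)] If $p\le\min\{L_j,\log1/\kappa\}^{-C_*/2}$, then $\mathbb P(F\subset\cD_j)\le L_j^{-\nu|F|}$ for every finite $F$ whose points have mutual distances larger than $L_j/2$.
\end{itemize}
\end{prop}

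The proof is given in Appendix~\ref{appC}.

\subsection{Decoupling of the resonant regions}\label{sec52}

Fix $N$ and a large integer $M$. Constants may now depend on $N$, $M$ and $f$. Let $\eps$ be small and $\eps^N\le\eta\le\eps^{1/N}$. Put $\ell:=\lceil\log1/\eps\rceil$ and choose any $j$ with
\begin{equation}\label{window}
\ell^{0.78}\le L_j\le\ell^{1.22}.
\end{equation}
Then $\Gamma_j\le\ell^{0.98}$, $m_j\ge\ell^{-0.02}$ and $L_j^{1.3}\ge\ell^{1.01}$. The hypothesis of Proposition~\ref{normal}(c) holds under the assumptions of either theorem.

We write $a\lesssim b$ if $a\le C_\delta\eps^{-\delta}b$ for every $\delta>0$. For instance, $\E^{C\Gamma_j}\lesssim1$. A quantity is \emph{negligible} if it is $O(\eps^{M'})$, where $M'\to\infty$ as $M\to\infty$. This notion is stable under square roots and under multiplication by fixed powers of $1/\eps$. In particular, $V^{(j)}$ is negligible.

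We consider the doubled system with perturbation $V=V_v+\hat H_1$, where $\hat H_1$ is any interaction on $\hat\A$ with $\|\hat H_1\|_{m_0}\le C$. The initial state is $\omega\otimes\omega'$ for any ground state $\omega$, and $\hat\rho_t$ denotes its evolution.

\medskip\noindent\textbf{(a) Dressing.} This step is the NEASS construction of \cite{Teufel,HT}, carried out with $Z_j$ alone. Write $\alpha_j(V)=\tilde V_v+K$. For a time-dependent interaction $S$ put $\alpha_t:=\E^{\I\cL_{S(t)}}\alpha_j$ and $\tilde\rho_t:=\hat\rho_t\circ\alpha_t^{-1}$. Then $\eta\,\partial_t\tilde\rho_t=\tilde\rho_t\circ\I\cL_{G(t)}$ with
\[
G=\E^{\I\cL_S}\alpha_j(\hat H+\eps fV)-\eta\int_0^1\E^{\I u\cL_S}(\dot S)\,\D u .
\]
Let $\cI$ and $\cR$ be the maps of Lemma~\ref{inverse} for $Z_j$. With $\ad_S:=\I[S,\cdot\,]$ set
\[
\Psi(S):=\sum_{i=0}^M\frac{\ad_S^i(\eps fK)}{i!}+\sum_{i=1}^M\frac{\ad_S^i(\eps f\tilde V_v)}{i!}+\sum_{i=2}^M\frac{\ad_S^iZ_j}{i!}-\eta\sum_{i=0}^M\frac{\ad_S^i\dot S}{(i+1)!}.
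\]
Define $S_0=0$ and $S_{n+1}=\cI\Psi(S_n)$, and take $S=S_{M+1}$.

By Lemmata~\ref{locality} and~\ref{inverse}, a commutator or an application of $\cI$ or $\cR$ costs a factor $\lesssim1$ and a small fraction of the decay rate. On interactions of size $\lesssim\eps$, the map $\Psi$ therefore has Lipschitz constant $\lesssim\eps+\eta$, at the price of one time derivative. By induction, $S_n$ has norm $\lesssim\eps$ and $S_{n+1}-S_n$ has norm $\lesssim\eps(\eps+\eta)^n$, and the same holds for their time derivatives.

We have $\ad_SZ_j+\Psi(S_M)=\cR\Psi(S_M)$. The difference $\Psi(S)-\Psi(S_M)$ and the Taylor remainders of the exponentials are negligible. So are the terms of diameter larger than $\ell^2$, which we drop. We obtain, with $m=m_j/C$,
\begin{equation}\label{G0}
G(t)=G_0(t)+\text{negligible in }\|\cdot\|_m,\qquad G_0(t)=Z+Y+\eps f(t)\tilde V_v+R(t).
\end{equation}
Here $Z$, $Y$ and $R$ are the truncations of $Z_j$, $Y^{(j)}$ and $\cR\Psi(S_M)+\sum_{i=1}^M\ad_S^iY^{(j)}/i!$. By \eqref{stable}, $Z$ is $(m,\Gamma)$-regular with $\Gamma=2\Gamma_j$. The interaction $R$ is a sum of reduced terms and of terms that meet $\cD_j$. It vanishes for $t\le0$, and $\|\partial_t^iR\|_m\lesssim\eps$ for $i\le M$. Finally, $S(t)$ is a polynomial in $f(t),\eta f'(t),\eta^2f''(t),\dots$, and it vanishes for $t\le0$.

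\medskip\noindent\textbf{(b) Clusters and boxes.} Put $D:=\ell^3$. Join two points of $\cD_j$ if their distance is at most $10D$, and call the components \emph{clusters}. The \emph{box} of a cluster $B$ is $T_B:=B_{4D}$. Different boxes have distance at least $2D$.

A cluster of diameter larger than $\ell^6$ contains, starting from any of its points, a chain of $\ell^2$ points with mutual distances larger than $D$ and consecutive distances at most $11D$. To see this, follow a path and always take the point after the last visit to the cube of radius $D$ around the previous point. By Proposition~\ref{normal}(c), such a chain starts at a given site with probability at most $(CD^dL_j^{-\nu})^{\ell^2}\le\E^{-\ell^2}$.

Let $n:=\lceil\E^{(N+1)\ell}\rceil$ and $n':=\lceil\E^{(N+2)\ell}\rceil$. Let $\mathcal E$ be the event that all clusters whose box meets $\Lambda_{n'}$ have diameter at most $\ell^6$. Then $\mathbb P(\mathcal E^c)\le\E^{-\ell^2/2}$. From now on we work on $\mathcal E$ and consider only these clusters.

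Let $G_B(t)$ be the compression of $G_0(t)$ to $\F_{T_B}$, let $H_B:=G_B(0)$, and let $E_B$ be its lowest eigenvalue. The terms of $Y$ in $T_B$ lie in $B_{\ell^2}$. We apply Lemma~\ref{energy} on $T_B$, with $\theta=\E^{-\ell^2}$ on $B_{\ell^2}$ and $\theta=1$ outside $B_D$. This is possible because $(\ell^2+\Gamma)/m\ll D$. It gives
\begin{equation}\label{boxgap}
H_B-E_B\ge\tfrac12\sum_{x\in T_B\setminus B_D}w(x)Q_x-\text{negligible}.
\end{equation}

\medskip\noindent\textbf{(c) The initial state.} We claim that
\begin{equation}\label{initial}
\tilde\rho_0(Q_x)\ \text{ for }\dist(x,\cD_j)>D,\qquad\text{and}\qquad\tilde\rho_0(H_B)-E_B,\qquad\text{are negligible.}
\end{equation}
For a finite set $T$ and a unit vector $\varphi\in\F_T$, put $M_\sigma=|\varphi\rangle\langle\sigma|\in\hat\A_T$ and $\mathcal C(A)=\sum_\sigma M_\sigma^*AM_\sigma$, where $\sigma$ runs through the occupation basis. This map resets $T$ to the state $\varphi$. Summing the ground state inequalities for the $M_\sigma$ gives, for $|T|\le\ell^C$,
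\begin{equation}\label{reset}
\sum_{X\cap T\ne\emptyset}\tilde\rho_0\big((\mathcal C-1)(Z+Y)(X)\big)\ge-\text{negligible}.
\end{equation}
We say that $X$ \emph{crosses} $T$ if it meets both $T$ and its complement. Take $\varphi=\Omega$ and $\dist(T,\cD_j)>\ell^2$. Then \eqref{reset} and \eqref{compress} yield
\[
\sum_{x\in T}w(x)\tilde\rho_0(Q_x)\le3\sum_{X\text{ crosses }T}\|Z(X)\|\sum_{x\in X}\tilde\rho_0(Q_x)+\text{negligible}.
\]
Let $\dist(x_0,\cD_j)>D$. Choose $\theta$ as in \eqref{theta} with $\theta(x_0)=1$, and with minimum $\theta_0=\E^{-\ell^2}$ attained outside $\Lambda_{D/4}(x_0)$. We integrate the last inequality over $T=\{\theta>s\}$, $s\in(\theta_0,1)$, and obtain
\[
\sum(\theta-\theta_0)\,w\,\tilde\rho_0(Q_x)\le\tfrac3{20}\sum\theta\,w\,\tilde\rho_0(Q_x)+\text{negligible},
\]
with sums over $x\in\Lambda_{D/2}(x_0)$. Since $w\ge\E^{-\Gamma}$, the first claim follows.

Next take $T=T_B$ and let $\varphi$ be a ground vector of $H_B$. The terms crossing $T_B$ are reduced and have distance more than $3D$ from $\cD_j$. By the first claim and \eqref{boxgap}, they and their compressions have negligible expectation in both $\tilde\rho_0$ and $\tilde\rho_0\circ\mathcal C$. So \eqref{reset} reads $E_B-\tilde\rho_0(H_B)\ge-$negligible, which is the second claim.

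\medskip\noindent\textbf{(d) Confinement.} The next lemma is the core of the proof. It requires no information on the spectrum of $H_B$ near $E_B$.

\begin{lem}\label{confine}
Let $\I\eta\,\partial_t\psi=G_B(t)\psi$ on $\F_{T_B}$, where $\psi(0)$ is a unit vector in the range of $\mathbf 1(H_B\le E_B+\eps)$. Then $\|(1-\sP_{B_{3D}})\psi(t)\|$ is negligible, uniformly in $\psi(0)$ and $t\in[0,2]$.
\end{lem}

\begin{proof}
Fix $y\in B$. The operator $\eps f(t)v(y)\sum_{x\in T_B}\tilde n_x$ commutes with $G_B(s)$ for all $s$ and with $\sP_{B_{3D}}$, so we may subtract it. We also subtract $E_B$. Then $G_B(t)=H_B-E_B+R_B(t)$, where $R_B$ consists of the compression of $R$ and of $\eps f\sum_x(v(x)-v(y))\tilde n_x$.

Put $\vartheta:=\eps^{1/(2N)}\ge\eta$ and $\phi:=\frac M2\log(1/\vartheta)$. Define $F$ as in \eqref{F} with
\[
u(z)=\min\{m(\dist(z,B)-2D)_+,\ \phi\}.
\]
Then $F=0$ on $\F_{B_D}$, and $F=\phi$ as soon as there is a particle outside $B_{3D}$. Operators in $\hat\A_{B_D}$ commute with $F$. On any set $X$, $u\circ\pi$ oscillates by at most $m\diam X+2\Gamma$. So by \eqref{conj}, both $\partial_t^iR_B$ and $\E^F\partial_t^iR_B\E^{-F}$ have norm $\lesssim\eps$, and hence at most $\vartheta$, for $i\le M$.

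We first bound the time derivatives $\psi_i:=(\I\eta\partial_t)^i\psi$. They satisfy
\begin{equation}\label{derivs}
\I\eta\,\partial_t\psi_i=\psi_{i+1}=(H_B-E_B)\psi_i+\sum_{l=0}^i\binom il\big((\I\eta\partial_t)^lR_B\big)\psi_{i-l},
\end{equation}
and $\|\psi_i(0)\|\le\eps^i$. The term $l=0$ belongs to the self-adjoint generator and does not change the norm. Therefore
\[
\|\psi_i(t)\|\le\eps^i+C\sum_{l=1}^i\eta^{l-1}\vartheta\sup_s\|\psi_{i-l}(s)\| .
\]
By induction, $\|\psi_i(t)\|\le C\vartheta^i$ for $i\le M$.

Next we prove an Agmon estimate. The terms of $Z$ on which $u\circ\pi$ is not constant lie outside $B_D$. So \eqref{conj}, \eqref{regular} and \eqref{boxgap} give
\[
\operatorname{Re}\,\E^F(H_B-E_B)\E^{-F}\ge\tfrac14\E^{-\Gamma}(1-\sP_{B_D})-\text{negligible}\ge\tfrac18\E^{-\Gamma}-\tfrac14\E^{-\Gamma}\sP_{B_D}.
\]
Take the expectation in $\E^F\varphi$ and use $\sP_{B_D}\E^F=\sP_{B_D}$. We get, for every $\varphi$,
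\begin{equation}\label{agmon}
\|\E^F\varphi\|\le8\E^\Gamma\|\E^F(H_B-E_B)\varphi\|+2\|\varphi\| .
\end{equation}

Finally let $x_i:=\vartheta^{-i/2}\sup_t\|\E^F\psi_i(t)\|$ and $x:=\max_{i\le M}x_i$. For $i<M$, \eqref{agmon} and \eqref{derivs} give $x_i\le C\E^\Gamma\vartheta^{1/2}x+C\le x/2+C$. Moreover $x_M\le C\E^\phi\vartheta^{M/2}=C$. Hence $x\le C$, and $\|(1-\sP_{B_{3D}})\psi(t)\|\le\E^{-\phi}x_0\le C\vartheta^{M/2}$.
\end{proof}

\medskip\noindent\textbf{(e) Decoupling.}

\begin{prop}\label{decouple}
On the event $\mathcal E$, for $t\in[0,2]$, the state $\tilde\rho_t$ agrees on the neutral part of $\hat\A_{\Lambda_n}$, up to a negligible error in norm, with a state $\rho^{\rm dec}_t$ that has the following properties. It has no particles outside the boxes, it evolves with the Hamiltonian $\sum_BG_B(t)$, and $\rho_t^{\rm dec}(Q_x)$ is negligible whenever $\dist(x,\cD_j)>3D$.
\end{prop}

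\begin{proof}
Let $\Lambda$ be the union of $\Lambda_{n'}$ and the boxes that meet it, and let $G^\Lambda$ be the compression of $G_0$ to $\F_\Lambda$. Its Lieb--Robinson velocity is $\lesssim1$, since the on-site term $\tilde V_v$ does not contribute \cite{BP,NSY}. An observable in $\Lambda_n$ therefore does not reach the boundary of $\Lambda$ in the time $2/\eta$. By Duhamel's formula and \eqref{G0}, $\tilde\rho_t$ agrees on $\Lambda_n$ with the $G^\Lambda$-evolution of $\tilde\rho_0|_{\hat\A_\Lambda}$, up to a negligible error.

Let $\Pi\in\hat\A_\Lambda$ be the product of the projections $\mathbf 1(H_B\le E_B+\eps)$ for all boxes and of $1-Q_x$ for all other $x\in\Lambda$. By \eqref{initial} and Markov's inequality, $\tilde\rho_0(1-\Pi)$ is negligible, because $|\Lambda|$ is bounded by a power of $1/\eps$. We may thus replace the initial state by a mixture of unit vectors $\psi\in\operatorname{Ran}\Pi$.

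Let $\psi(t)$ evolve with $\sum_BG_B(t)$. The terms of $G^\Lambda$ that meet no box are reduced and annihilate $\psi(t)$. Thus $(G^\Lambda-\sum_BG_B)\psi(t)$ involves only terms that cross a box, and their compressions. These are reduced and lie outside all $B_{3D}$. Lemma~\ref{confine} is an operator norm bound on $\F_{T_B}$, so it applies also to entangled $\psi$, and it shows that the vector is negligible. By Duhamel's formula, $\psi(t)$ differs negligibly from the $G^\Lambda$-evolution of $\psi$.
\end{proof}

\subsection{Proof of the adiabatic theorem}

\begin{proof}[Proof of Theorem~\ref{thm1}]
For $\ell$ and $j$ related by \eqref{window} we have $\ell^4\le L_j^{5.2}$, and the probability that $\cD_j$ meets $\Lambda_{L_j^{5.2}}$ is at most $CL_j^{5.2d-\nu}$. By the Borel--Cantelli lemma, almost surely for every $N$ and all large $\ell$, the event $\mathcal E$ occurs and $\cD_j\cap\Lambda_{\ell^4}=\emptyset$. This event does not depend on $V$ and $f$.

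For local $A$, the operator $\alpha_t(A)$ differs negligibly from an element of $\hat\A_{\Lambda_D}$. By \eqref{initial}, $\omega(A)-\langle\Omega,\alpha_j(A)\Omega\rangle$ is negligible for every ground state $\omega$. So the ground state is unique.

Take $\hat H_1=H_1$, let $j$ be the smallest index with $L_j\ge\ell^{0.8}$, and define
\[
\Pi^{\eps,\eta}_t(A):=\langle\Omega,\alpha_t(A)\Omega\rangle,\qquad A\in\A .
\]
If $\eps$ is not small we put $\Pi_t^{\eps,\eta}:=\omega$. The two copies evolve independently. So statement~1 follows from Proposition~\ref{decouple} with $M$ large. Statements~2 and~3 follow from the form of $S(t)$.

For $t\ge1$, $S-\eps\,\cI K$ has norm $\lesssim\eps^2$. With $\chi_j(A):=\langle\Omega,\I\cL_{\cI K}\alpha_j(A)\Omega\rangle$ we obtain
\[
\rho^{\eps,\eta}_1(A)=\omega(A)+\eps\chi_j(A)+O(\eps^{2-\delta})
\]
for \emph{every} $j$ that satisfies \eqref{window}. For $\eps=\eps_j:=\exp(-L_j^{1.25})$, both $j$ and $j+1$ do. Hence $\chi_j(A)$ converges to a limit $\chi(A)$, and $\chi_j(A)-\chi(A)=O(\eps_j^{1-\delta})$. Our choice of $j$ gives $\eps_j\le\eps$, so the expansion in statement~4 holds.

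It remains to identify $\chi$. By Duhamel's formula, $\rho_1^{\eps,\eta}(A)-\omega(A)$ equals $\eps$ times the expression under the limit in \eqref{kubo}, with $\omega$ replaced by $\rho_s^{\eps,\eta}$. By a second application and the Lieb--Robinson bound, replacing $\rho_s^{\eps,\eta}$ by $\omega$ causes an error $O(\eps^2\eta^{-2d-4})$. Choose $\eps=\eta^{4d+8}$, divide by $\eps$, and let $\eta\to0$.
\end{proof}

\subsection{Proof of the quantisation of the Hall conductivity}

\begin{proof}[Proof of Theorem~\ref{thm2}]
We may assume that $\eps$ is small. We show that the second copy carries the current $-\eps\sigma_P$, and that the total current is almost zero.

Let $\hat H_1=-\D\Gamma(X_2^{\rm od})$ act on the second copy, where $X_2^{\rm od}:=[P,[P,X_2]]$. The one-body Hamiltonian of that copy is then $2P-1+\eps f(X_2-X_2^{\rm od})$. It commutes with $P$, so $\omega'$ is exactly stationary. For $t\ge1$ and with $P'=1-P$, its current density is
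\[
\tau\big(P'\,\I[2P-\eps X_2^{\rm od},X_1]\big)=-\I\eps\,\tau\big(P'[[P,X_1],[P,X_2]]\big)=-\eps\sigma_P .
\]
Let $\hat J:=\I[\hat H+\eps V,V_{x_1}]$ be the total current. For $t\ge1$ we thus have
\begin{equation}\label{split}
\hat\rho_t(\hat J_{\Lambda_n})=\rho_t^{\eps,\eta}(J_{\Lambda_n})-\eps\sigma_P|\Lambda_n|+O(n).
\end{equation}

For $t\ge1$ the frame $\alpha=\alpha_t$ is constant, and $G=\alpha(\hat H+\eps V)$. By Proposition~\ref{normal}(b) and Duhamel's formula, $\alpha(V_{x_1})=\tilde V_{x_1}+K_1$ with $\|K_1\|_m\lesssim1$. Hence
\[
\alpha(\hat J)=\I[G,\tilde V_{x_1}]+\I[G,K_1].
\]
All terms on both sides are traceless. By Lemma~\ref{boundary}, up to an error $\lesssim n$,
\[
\hat\rho_t(\hat J_{\Lambda_n})=\tilde\rho_t\big(\I[G,\tilde V_{x_1}]_{\Lambda_n}\big)+\eta\,\partial_t\tilde\rho_t\big((K_1)_{\Lambda_n}\big).
\]
The time integral of the last term is $\lesssim\eta|\Lambda_n|$.

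In the first term we may, on $\mathcal E$, replace $G$ by $G_0$ and $\tilde\rho_t$ by $\rho^{\rm dec}_t$. The terms of $\I[G_0,\tilde V_{x_1}]$ that are not contained in a box are reduced and have negligible expectation. The boxes cut by the boundary of $\Lambda_n$ contribute $\lesssim n$. For any other box fix $y\in B$ and put $P_B:=\sum_{x\in T_B}(x_1-y_1)\tilde n_x$. Up to a negligible error, this box contributes
\[
\rho_t^{\rm dec}\big(\I[G_B,P_B]\big)=\eta\,\partial_t\rho^{\rm dec}_t(P_B),\qquad\|P_B\|\le C\ell^6|T_B| .
\]
Altogether, $|\int_1^2\hat\rho_t(\hat J_{\Lambda_n})\D t|\lesssim\eta|\Lambda_n|+n$ on $\mathcal E$.

Now use \eqref{split} and $1/n\le\eta$, together with the trivial bound $|j_n^{\eps,\eta}|\le C$ on $\mathcal E^c$. This gives $\mathbb E|j_n^{\eps,\eta}-\eps\sigma_P|\lesssim\eta$ for the particular $n$ of Section~\ref{sec52}. The same bound holds for all translates of $\Lambda_n$. Tiling a large cube by such translates causes a further error $O(1/n)$ and proves the theorem.
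\end{proof}

\appendix

\section{Quasi-locality estimates}\label{appA}

For an automorphism $\alpha$ we define the interaction $\alpha(\Phi)$ by splitting $\alpha(\Phi(X))$ into $\sE_X\alpha(\Phi(X))$ and the terms $(\sE_{X_s}-\sE_{X_{s-1}})\alpha(\Phi(X))$, $s\ge1$, which we assign to $X_s$. This preserves neutrality and tracelessness.

\begin{lem}\label{locality}
Let $0<\sigma\le\mu\le1$.
\begin{itemize}
\item[(a)] $\|[\Phi,\Psi]\|_{\mu-\sigma}\le C\sigma^{-d}\|\Phi\|_\mu\|\Psi\|_\mu$ and $\|[V_v,\Phi]\|_{\mu-\sigma}\le C\sigma^{-d-1}\|\Phi\|_\mu$. The same holds for $\tilde V_v$.
\item[(b)] For $|t|\le1$, $\E^{\I t\cL_S}$ is $(\mu/2,\,C+C\mu^{-d}\|S\|_\mu)$-local.
\item[(c)] The product of a $(\mu,\Gamma)$-local and a $(\mu,\Gamma')$-local automorphism is $(\mu/3,\,\Gamma+\Gamma'+C\log(\E/\mu))$-local.
\item[(d)] If $\alpha$ is $(\mu,\Gamma)$-local, then $\|\alpha(\Phi)\|_{\mu/4}\le C\mu^{-2d-1}\E^\Gamma\|\Phi\|_{\mu/2}$.
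\end{itemize}
\end{lem}

\begin{proof}
For (a), note that the diameter is subadditive on overlapping sets and that $|X|\le C\sigma^{-d}\E^{\sigma\diam X}$. In the commutator with a neutral term, a constant may be subtracted from $v$.

Part (b) is the Lieb--Robinson bound \cite{HK,NSY}. The difference between the dynamics and its restriction to $X_s$ is bounded by a sum over chains of overlapping terms that lead from $X$ out of $X_s$. This sum is at most $|X|\,\|A\|\exp(2s_0-\mu s/2)$, where $s_0=\sup_x\sum_{X'\ni x}|X'|\E^{\mu\diam X'/2}\|S(X')\|$.

For (c), truncate at distance $s/2$ after each factor. For (d), the term assigned to $X_s$ has norm at most $C|X|\E^{\Gamma-\mu s}\|\Phi(X)\|$ and diameter at most $\diam X+2s$. It contains $x$ only if $X$ meets $\Lambda_s(x)$. Now sum over $X$ and $s$.
\end{proof}

\begin{lem}\label{boundary}
If $\Phi$ and $\Phi'$ have traceless terms and the same Liouvillian, then
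\[
\|\Phi_{\Lambda_n}-\Phi'_{\Lambda_n}\|\le C\mu^{-1}n^{d-1}(\|\Phi\|_\mu+\|\Phi'\|_\mu).
\]
The differences $\alpha(\Phi_{\Lambda_n})-\alpha(\Phi)_{\Lambda_n}$ and $\cL_\Psi(\Phi_{\Lambda_n})-[\Psi,\Phi]_{\Lambda_n}$ are bounded by $C\mu^{-C}n^{d-1}$ times the corresponding bounds in Lemma~\ref{locality}(d) and (a).
\end{lem}

\begin{proof}
The operator $A=\sum_{X\cap\Lambda_n\ne\emptyset}(\Phi-\Phi')(X)$ commutes with $\hat\A_{\Lambda_n}$. So $\sE_{\Lambda_n}A$ is a traceless scalar, that is, zero. Thus only terms crossing $\Lambda_n$ contribute to $\Phi_{\Lambda_n}-\Phi'_{\Lambda_n}$, and their norms add up to at most the stated bound. The other two differences also consist of crossing terms only.
\end{proof}

\section{Inverting the Liouvillian of a regular interaction}\label{appB}

Let $Z$ be $(m,\Gamma)$-regular. The operator $Z$ lies between two positive multiples of $\sum_xQ_x$, so its form domain is invariant under bounded functions of the occupation numbers. Powers of $1/m$ and of $\Gamma$ are bounded by $\E^{C\Gamma}$.

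Two facts follow directly from \eqref{regular}. First, the compression of $Z$ to $\F_T$ is regular as an interaction on $T$, so the lemmata below hold for it as well. Second, if $m'\le m/4$ and $Z'$ is reduced, then
\begin{equation}\label{stable}
\|Z'\|_{m'}\le\E^{-3\Gamma}/100\quad\Longrightarrow\quad Z+Z'\text{ is }(m',2\Gamma)\text{-regular with }w/2\text{ and }\pi .
\end{equation}

\subsection{Localisation of the energy}

Let $Y\in\hat\A_\Lambda$ be even and self-adjoint, and suppose that $Z+Y\ge A$. Compress this inequality to $\F_\Lambda$ and denote the compression of $A$ by $A^\Lambda$. The compression of a crossing term is reduced, so
\begin{equation}\label{compress}
Z_\Lambda+Y\ge A^\Lambda-\sum_{x\in\Lambda}\ \sum_{X\ni x,\,X\not\subset\Lambda}\|Z(X)\|\,Q_x .
\end{equation}
For a bounded function $\chi\ge0$ put
\[
Z[\chi]:=\sum_X(\min_X\chi)\,Z(X)=\int_0^\infty Z_{\{\chi>s\}}\,\D s,\qquad b_\chi(x):=\sum_{X\ni x}\|Z(X)\|\osc_X\chi .
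\]
When \eqref{compress} is integrated over the level sets of $\chi$, the error terms add up to at most $\sum_xb_\chi(x)Q_x$. We use weights
\begin{equation}\label{theta}
\theta=\E^{u\circ\pi},\quad u:\R^d\to[\log\theta_0,0]\ \text{ $m$-Lipschitz},\qquad\text{for which}\quad b_\theta\le\theta w/20
\end{equation}
by \eqref{regular}.

\begin{lem}\label{energy}
Let $Y\in\hat\A_S$ be even and self-adjoint, and let $\theta$ be as in \eqref{theta} with $\theta=\theta_0$ on $S$. Then, with $E=\inf\operatorname{spec}(Z+Y)$,
\[
Z+Y-E\ge\tfrac12\sum_x\theta(x)w(x)Q_x-2\theta_0\|Y\| .
\]
\end{lem}

\begin{proof}
We have $Z=Z[\theta]+Z[1-\theta]+\sum_X(\osc_X\theta)Z(X)$, and the last sum is at least $-\sum b_\theta Q_x$. By \eqref{compress}, $Z[\theta]\ge\sum(\theta w-b_\theta)Q_x$. The sets $\{1-\theta>s\}$ with $s<1-\theta_0$ contain $S$. So \eqref{compress} also gives $Z[1-\theta]+(1-\theta_0)(Y-E)\ge-\sum b_\theta Q_x$. Add these bounds and use $|E|\le\|Y\|$.
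\end{proof}

\subsection{The inverse Liouvillian}

For a bounded $m$-Lipschitz function $u\ge0$, define a multiplication operator in the occupation basis by
\begin{equation}\label{F}
F:=\max\{u(\pi(x)):x\text{ occupied}\},\qquad F\Omega:=0 .
\end{equation}
Fix the configuration outside a set $X$. On the range of $Q_X$, $F$ then varies by at most $\osc_X(u\circ\pi)\le m\diam\pi(X)$. For a reduced $A\in\hat\A_X$, the operator $\E^FA\E^{-F}-A$ therefore lives on the range of $Q_X$, and
\begin{equation}\label{conj}
\|\E^FA\E^{-F}-A\|\le\big(\E^{\osc_X(u\circ\pi)}-1\big)\|A\| .
\end{equation}

\begin{lem}\label{inverse}
There are linear maps $\cI$ and $\cR$ on interactions such that $\cR\Phi$ is reduced and $\Phi+\I[\cI\Phi,Z]=\cR\Phi$. For $0<\sigma\le\mu\le m/8$, both $\|\cI\Phi\|_{\mu-\sigma}$ and $\|\cR\Phi\|_{\mu-\sigma}$ are at most $\sigma^{-d}\E^{C\Gamma}\|\Phi\|_\mu$.
\end{lem}

\begin{proof}
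We treat each term $A=\Phi(X)$ separately, and may assume $\langle\Omega,A\Omega\rangle=0$. Let $\psi=Z^{-1}A\Omega\in\Omega^\perp$. By \eqref{conj} and \eqref{regular}, $\operatorname{Re}\E^FZ\E^{-F}\ge\frac12\E^{-\Gamma}$ on $\Omega^\perp$. Taking $u=m\min\{\dist(\cdot,X),s\}$, we obtain the Combes--Thomas bound
\[
\|(1-\sP_{X_s})\psi\|\le2\E^{3\Gamma-ms}\|A\| .
\]
Put $\psi_0=\sP_X\psi$ and $\psi_s=(\sP_{X_s}-\sP_{X_{s-1}})\psi$. These vectors have charge zero. The terms of $\cI\Phi$ are
\[
S_s:=-\I|\psi_s\rangle\langle\Omega|+\I|\Omega\rangle\langle\psi_s|\in\hat\A_{X_s}.
\]
The self-adjoint operator $A':=A-\I\sum_s\cL_ZS_s$ annihilates $\Omega$. It has approximations $A_s\in\hat\A_{X_s}$, linear in $A$, with error at most $|X|\E^{C\Gamma-ms/2}\|A\|$: keep $S_i$ and $Z(X')$ if $i+\diam X'\le s$. Since $\|A_s\Omega\|\le\|A_s-A'\|$, the reduced operators $Q_{X_s}A_sQ_{X_s}$ approximate $A'$ with at most three times this error. Their successive differences are the terms of $\cR\Phi$. The norm bounds follow as in Lemma~\ref{locality}(d).
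\end{proof}

\begin{lem}\label{step}
There is a constant $C_0$ such that the following holds. If $\|V\|_m\le\lambda\le\E^{-C_0\Gamma}$ and $1\le N\le\E^\Gamma$, then
\[
\E^{\I\cL_S}(Z+V)=Z+Z'+V'
\]
with $Z'$ reduced, $\|S\|_{m/128},\|Z'\|_{m/128}\le\lambda^{1/2}$ and $\|V'\|_{m/128}\le\lambda^{N/2}$.
\end{lem}

\begin{proof}
We start at the rate $m/8$ and give up $\sigma=m/(400N^2)$ in each commutator and each application of $\cI$ or $\cR$. The total loss below is less than $m/16$, and each operation costs at most a factor $\Theta=\E^{C\Gamma}$. Put
\[
\Psi(S)=\sum_{i=0}^N\frac{\ad_S^iV}{i!}+\sum_{i=2}^N\frac{\ad_S^iZ}{i!},\qquad S_0=0,\qquad S_{n+1}=\cI\Psi(S_n).
\]
On interactions of norm at most $2\Theta\lambda$, $\Psi$ has Lipschitz constant at most $\Theta^5\lambda$. So by induction $\|S_{n+1}-S_n\|\le\Theta\lambda(\Theta^6\lambda)^n$ for $n\le N$.

Take $S=S_{N+1}$ and $Z'=\cR\Psi(S_N)$. Then
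\[
V'=\Psi(S)-\Psi(S_N)+\int_0^1\frac{(1-t)^N}{N!}\,\E^{\I t\cL_S}\ad_S^{N+1}(Z+V)\,\D t .
\]
By Lemma~\ref{locality}, its norm is at most $(\Theta^C\lambda)^{N+1}$. Now choose $C_0$ large.
\end{proof}

\section{The multiscale construction}\label{appC}

In this appendix we prove Proposition~\ref{normal}. Fix $k\ge1$ with $(3/2)^k\ge d$, and put
\[
\nu=5d(3/2)^k,\qquad C_*=2\nu(3/2)^k,\qquad r_*=\lceil100(3/2)^k\rceil,\qquad s_j=\lceil L_j^{1.01}\rceil .
\]
We take $L_0$ large and $\lambda_0=\exp(-L_0^{1.4})$. Let $j_0$ be the first $j\ge k$ with $L_j\ge\log1/\kappa$, and $j_0=\infty$ if $\kappa=0$.

\subsection{The induction}

We set $\cD_0=\cD$. For $j\ge j_0$, a \emph{candidate} of stage $j$ is a non-empty set $B\subset\cD_j$ such that
\begin{itemize}
\item $\diam B\le L_j$ and $\dist(B,\cD_j\setminus B)>L_j^{1.4}$, and
\item $B$ does not contain $r_*$ points with mutual distances larger than $L_{j-k}$.
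\end{itemize}
For $j<j_0$ there are no candidates. Since $L_{j-k}^d\le L_j$, each candidate has a connected set $X_B\supset B_{L_{j-k}}$ with $|X_B|=s_j$, and we fix one. A candidate is either \emph{resolved} or \emph{fails}, as defined below. We obtain $\cD_{j+1}$ from $\cD_j$ by removing the resolved candidates. A failed candidate is later removed as a whole or not at all.

The following terms are \emph{withheld} at stage $j$:
\begin{itemize}
\item $Y_x$ for $x\in\cD_j$;
\item $\kappa\Xi(X_B)$ for the candidates $B\subset\cD_j$ of all stages up to $j$;
\item $\kappa\Xi(X)$ for $|X|>L_j^{1.3}$.
\end{itemize}
Let $\hat H_j$ be $\hat H$ without these terms. We construct $(m_j,\Gamma_j)$-local frames that satisfy Proposition~\ref{normal}(b) and
\begin{equation}\label{ind}
\alpha_j(\hat H_j)=Z_j+V_j,\qquad Z_j\ (m_j,\Gamma_j)\text{-regular with }w_j,\pi_j,\qquad\|V_j\|_{m_j}\le\exp(-L_j^{1.3}).
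\end{equation}
Part (a) of the proposition then follows from Lemma~\ref{locality}(d). The construction has two further properties.

\begin{itemize}
\item[(H1)] The objects of stage $j$ are determined without inspecting the coefficients of $\Xi(X)$ for $|X|>L_j^{1.3}$, or of $\Xi(X_B)$ for candidates of stage $j$. Conditionally on everything inspected, these coefficients are therefore still independent and uniform. All choices are made measurably.
\item[(H2)] We have $\alpha_{i+1}=\E^{\I\cL_{S_i}}\beta_i\alpha_i$ with $\|S_i\|_0\le\E^{-L_i}$, $w_{i+1}=\theta_iw_i/4$ and $\pi_{i+1}=c_i\circ\pi_i$. Outside a family of cubes at distance at least $L_i^{1.4}/2$ from $\cD_{i+1}$, the maps $\beta_i$ and $c_i$ are the identity and $\theta_i=1$. Each of these cubes is mapped into itself by $c_i$.
\end{itemize}

To start the induction, consider the self-adjoint unitary
\[
\mathcal U=\begin{pmatrix}1-P&P\\P&1-P\end{pmatrix}.
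\]
It is the exponential of an imaginary multiple of $1-\mathcal U$, whose kernel decays exponentially by the Combes--Thomas estimate. It transforms $h\oplus(2P-1)$ into $h_+\oplus(-h_-)$, where
\[
h_+=h(1-P)+P,\qquad h_-=1-P-hP,\qquad h_\pm\ge\min\{g,1\}.
\]
Let $\alpha_0$ be the second quantisation of $\mathcal U$, followed by the particle--hole transformation of the second copy. It maps the free part of $\hat H$ to $Z_0=\D\Gamma(h_+\oplus\overline{h_-})$. For $L_0$ large, $Z_0$ is regular with $w_0=\min\{g,1\}$ and $\pi_0=\mathrm{id}$. The remaining claims for $j=0$ follow from Lemma~\ref{locality} and the choice of $\lambda_0$.

We now pass from $j$ to $j+1$, and write $L,m,\Gamma,Z,w,\pi$ for the data of stage $j$. For a candidate $B$, let $Y_B$ be the image under $\alpha_j$ of the sum of the $Y_x$, $x\in B$, and of the withheld $\kappa\Xi(X_{B'})$, $B'\subset B$. Thus $\|Y_B\|\le CL^d$. In this appendix we put
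\[
H_B:=Z+Y_B,\qquad E_B:=\inf\operatorname{spec}H_B,\qquad\gamma:=\exp(-L^{1.02}).
\]
We call $B$ \emph{resolved} if $E_B$ is a simple eigenvalue and there is no other spectrum below $E_B+\gamma$.

\subsection{A Wegner estimate}

Put $t_l:=L_l^{0.9}$ and $T:=B_{3t_{j-k}}$. We first show that the low-lying states live on this thin set.

\begin{lem}\label{thin}
If $\|\psi\|=1$ and $\langle\psi,H_B\psi\rangle\le E_B+\gamma$, then $\|(1-\sP_T)\psi\|\le10^{-2}$.
\end{lem}

\begin{proof}
Let $j-k\le l\le j$. Powers of $L$ are then bounded by powers of $L_l$, and $m\ge L_l^{-0.01}$.

The operator $\alpha_j^{-1}(Y_B)$ is within $CL^d\E^{-t_l}$ of $\hat\A_{B_{t_l}}$. The frame $\alpha_l$ is $(m_l,\Gamma_l)$-local. By (H2), $\alpha_j\alpha_l^{-1}$ changes an operator of norm one in $\hat\A_{B_{2t_l}}$ by at most $L^C\E^{-L_l}$. Hence $Y_B$ is within $\exp(-L_l^{0.85})$ of a self-adjoint even element of $\hat\A_{B_{2t_l}}$.

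We apply Lemma~\ref{energy} to this element, with
\[
u(z)=-m\min\{(\tfrac{11}4t_l-\dist(z,B))_+,\ t_l/2\}.
\]
By (H2) we have $u\circ\pi_j=u\circ\pi_l$, and $\pi_l$ moves points by at most $L_l^{0.81}$. So $\theta=\theta_0\le\exp(-L_l^{0.89}/2)$ on $B_{2t_l}$, and $\theta=1$ outside $B_{3t_l}$. This gives
\[
\sum_{x\notin B_{3t_l}}w_j(x)\langle\psi,Q_x\psi\rangle\le8\exp(-L_l^{0.85}).
\]
For $l<j$ and $x\in B_{3t_{l+1}}$, (H2) gives $w_j(x)\ge4^{-k}w_l(x)\ge4^{-k}\exp(-L_l^{0.8})$. For $l=j$ this lower bound holds for all $x$. Summing over $l$ proves the claim.
\end{proof}

In particular, the spectrum of $H_B$ in $[E_B,E_B+\gamma]$ consists of finitely many eigenvalues of finite multiplicity.

\begin{lem}\label{wegner}
Conditionally on everything inspected before, the candidates of stage $j$ fail independently, each with probability at most $\E^{-L}$.
\end{lem}

\begin{proof}
By (H1), the only uninspected variables in $H_B$ are $\xi=(\xi_{X_B,i})_i$. This gives the independence. Put $s=s_j$. If $B$ fails, there are two orthonormal eigenvectors $\psi_0,\psi_1$ with definite charge and with energies at most $E_B+\gamma$. Let $\rho_i:=\langle\psi_i,\alpha_j(\cdot)\psi_i\rangle$. We show that $\rho_0$ and $\rho_1$ are distinguished by one of the $e_{X_B,i}$.

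By Lemma~\ref{thin}, the expectations of the neutral operator $A=|\sP_T\psi_0\rangle\langle\sP_T\psi_0|\in\hat\A_T$ in $\psi_0$ and $\psi_1$ differ by at least $0.9$. By (H2) and the locality of $\alpha_{j-k}$, the operator $\alpha_j^{-1}(A)$ is within $0.1$ of a gauge invariant $A'\in\hat\A_{X_B}$.

It remains to eliminate the second copy. Each of its generators is a sum $c+c'^*$, where $c$ and $c'$ annihilate $\omega'$, are exponentially localised, and satisfy $\cL_{\hat H_j}c=-c$ and likewise for $c'$. They commute with the even operators of the first copy. With $\tilde c=\alpha_j(c)$ and the eigenvalue $E_i$ of $\psi_i$, \eqref{ind} gives
\[
(H_B-E_i+1)\,\tilde c\,\psi_i=-(\cL_{V_j}\tilde c)\,\psi_i,\qquad\text{so}\qquad\|\tilde c\,\psi_i\|\le\exp(-L^{1.2}).
\]
Expand $A'$ in monomials and normal order the second copy with respect to $\omega'$. This produces at most $\E^{Cs\log s}$ terms with coefficients at most $\E^{Cs}$. Each term that is not fully contracted has expectation at most $\E^{Cs}\exp(-L^{1.2})$ in $\rho_i$. The fully contracted terms add up to a gauge invariant $A''\in\A_{X_B}$ with $\|A''\|\le\E^{Cs}$ and $|(\rho_0-\rho_1)(A'')|\ge\frac12$. Hence $|(\rho_0-\rho_1)(e_{X_B,i})|\ge\E^{-Cs}$ for some $i$.

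As a function of $\xi_i\in\R$, the energy $E_B$ is concave, with Lipschitz constant $\lambda=\kappa\E^{-as}$. Use $\psi_0$ and $\psi_1$ as trial vectors at $\xi_i\pm t$. For $t=3\gamma\E^{Cs}/\lambda$ we obtain
\[
2E_B(\xi_i)-E_B(\xi_i+t)-E_B(\xi_i-t)\ge\lambda t\,\E^{-Cs}-2\gamma=\gamma .
\]
The left-hand side is non-negative for all $\xi_i$, and its integral over $\R$ is at most $2\lambda t^2$. By Markov's inequality and a sum over $i$, the probability of failure is at most $\E^{Cs}\gamma/\kappa$. This is less than $\E^{-L}$, because $\log1/\kappa\le L$.
\end{proof}

\subsection{Absorbing the resolved candidates}

Let $r:=L^{1.1}$. We call a quantity \emph{small} if it is at most $\E^{-mr/C}$. Note that $mr\ge L^{1.09}$, so small quantities are much less than $\gamma$. For each resolved $B$ fix $y_B\in B$ and write $\Lambda^B_s:=\Lambda_s(y_B)$.

\medskip\noindent\textbf{(a) One candidate.} Let $\psi_B$ be the ground vector of $H_B$. Up to a small error, $Y_B$ lies in $\hat\A_{\Lambda^B_{r/8}}$. By Lemma~\ref{energy}, $\|(1-\sP_{\Lambda^B_{r/2}})\psi_B\|$ is small. Let $\varphi_B$ be the normalisation of $\sP_{\Lambda^B_r}\psi_B$. Only the terms of $Z$ that cross $\Lambda_r^B$ fail to commute with $\sP_{\Lambda^B_r}$. Such a term either is disjoint from $\Lambda^B_{r/2}$ or has diameter at least $r/2$. Hence $\|(H_B-E_B)\varphi_B\|$ is small.

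Choose a configuration $\sigma$ in $\Lambda_r^B$ with the same charge as $\varphi_B$, and a neutral unitary $U\in\hat\A_{\Lambda^B_r}$ with $U|\sigma\rangle=\varphi_B$. Let $\beta_B$ be $A\mapsto U^*AU$, followed by the particle--hole transformation of the modes occupied in $\sigma$. The latter only changes signs in $\tilde n_x$, up to constants. On even operators it is implemented by a product of Majorana operators. So there $\beta_B(A)=\tilde U^*A\tilde U$, with a unitary $\tilde U\in\hat\A_{\Lambda^B_r}$ such that $\tilde U\Omega=\varphi_B$. Therefore
\[
\tilde U^*(H_B-E_B)\tilde U=Z+W_B^0,\qquad W_B^0:=\sum_{X\cap\Lambda^B_r\ne\emptyset}(\beta_B-1)Z(X)+\beta_B(Y_B)-E_B .
\]
We have $\|W_B^0\|\le\E^{2\Gamma}$ and $\|(1-\sE_{\Lambda^B_s})W^0_B\|\le\E^{C\Gamma-ms/4}$ for $s\ge2r$. Moreover, $\|W_B^0\Omega\|$ is small. So the reduced operator
\[
W_B:=Q_{\Lambda^B_{2r}}\big(\sE_{\Lambda^B_{2r}}W_B^0\big)Q_{\Lambda^B_{2r}}
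\]
differs from $W_B^0$ by a small amount. Since $(Z+W_B)\Omega=0$, the min--max principle gives
\begin{equation}\label{onegap}
Z+W_B\ge\tfrac\gamma2\,(1-|\Omega\rangle\langle\Omega|).
\end{equation}

\medskip\noindent\textbf{(b) Regularity of $Z^\sharp:=Z+\sum_BW_B$.} Let $\theta$ be given by \eqref{theta} with
\[
u(z)=-\min\{m(\tfrac52r-\min_B|z-y_B|)_+,\ L^{1.03}\}.
\]
Then $\theta=\theta_0=\exp(-L^{1.03})$ on the cubes $\Lambda^B_{2r}$, and $\theta=1$ outside the cubes $\Lambda_{3r}^B$. Let $\chi_B$ be the restriction of $1-\theta$ to $\Lambda^B_{3r}$. Integrating \eqref{compress} for the inequality \eqref{onegap} gives
\[
Z[\chi_B]+W_B\ge\big((1-\theta_0)\tfrac\gamma2-\theta_0\|W_B\|\big)Q_{\Lambda^B_{2r}}-\sum_{x\in\Lambda^B_{3r}}b_{\chi_B}(x)Q_x ,
\]
and the first coefficient is positive.

If $X$ meets at most one of the cubes $\Lambda^B_{3r}$, then $\osc_X\chi_B\le\osc_X\theta$, and the coefficient of $Z(X)$ in $Z-Z[\theta]-\sum_BZ[\chi_B]$ is $\osc_X\theta$. The other sets $X$ have diameter at least $L^{1.4}/2$, and their total weight at a site is much less than $\theta_0\E^{-\Gamma}$. As in Lemma~\ref{energy}, we conclude that
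\[
Z^\sharp\ge\tfrac12\sum_x\theta(x)w(x)Q_x .
\]

Define $c:\R^d\to\R^d$ by
\[
c(y_B+z)=y_B+2(1-5r/|z|)_+\,z\qquad\text{for }|z|\le10r,
\]
and as the identity elsewhere. This map is $3$-Lipschitz, moves points by at most $5r$, and collapses the cube of radius $5r$ around each $y_B$ to a point. Let $\mu=m/C_1$ with $C_1\ge100$. We claim that $Z^\sharp$ is $(\mu,10\mu r)$-regular, with weight $\theta w/2$ and map $c\circ\pi$.

The bounds on the norm, the weight and the displacement are clear. In the second condition of \eqref{regular}, the terms $W_B$ do not contribute. If $\theta(x)=1$, the condition follows from the old one, because $3\mu\le m/2$. If $\theta(x)<1$, then every term of diameter at most $r$ that contains $x$ is collapsed to a point. The longer terms contribute at most $\E^{\Gamma-mr/2}$, which is much less than $\theta_0\E^{-\Gamma}$.

\medskip\noindent\textbf{(c) Closing the induction.} Let $\beta_j$ be the product of the $\beta_B$. It enlarges supports by at most $2r$. The set $\cD_{j+1}$ is now known, and so are the candidates of stage $j+1$. Their sets $X_B$ have size $s_{j+1}>L^{1.3}$, so their coefficients have not been inspected. We have
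\[
\beta_j\alpha_j(\hat H_{j+1})=Z^\sharp+V^\sharp .
\]
Here $V^\sharp$ consists of $\beta_j(V_j)$, the newly released terms of $\Xi$ with $|X|>L^{1.3}$, the operators $W_B^0-W_B$, and the corrections from those terms of $Z$ and $Y_B$ that meet two of the cubes $\Lambda^B_r$. By the bounds above and Lemma~\ref{locality}(d), for $C_1$ large,
\[
\|V^\sharp\|_\mu\le\lambda:=\E^{-mr/C}\le\E^{-10C_0\mu r}.
\]
The terms of $Z^\sharp$ and $V^\sharp$ are even, but they need not be neutral in the new frame. The Liouvillian of their sum is gauge invariant, however. So we may average all terms over the new gauge group, which preserves all bounds.

Now apply Lemma~\ref{step} with $N=\lceil L\rceil$, and call the generator $S_j$. Put $\alpha_{j+1}=\E^{\I\cL_{S_j}}\beta_j\alpha_j$ and $Z_{j+1}=Z^\sharp+Z'$. Since $\lambda\le\exp(-L^{1.08})$, the new remainder is at most $\exp(-L^2)\le\exp(-L_{j+1}^{1.3})$. The decay rates have dropped only by a constant factor, while $m_{j+1}=m^{3/2}$. All prefactors are at most $\E^{Cr}$, while $\Gamma_{j+1}=L^{1.2}$. So \eqref{stable} and Lemma~\ref{locality} give \eqref{ind} and the locality of $\alpha_{j+1}$. Properties (H1) and (H2) hold by construction.

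For Proposition~\ref{normal}(b), note that $\beta_j(\tilde V_v)$ differs from the new $\tilde V_v$ by one term of norm at most $Cr^{d+1}$ in each cube $\Lambda^B_r$. Moreover,
\[
\E^{\I\cL_{S_j}}(\tilde V_v)=\tilde V_v+\int_0^1\E^{\I u\cL_{S_j}}(\ad_{S_j}\tilde V_v)\,\D u .
\]
Hence $\|K_{j+1}(v)\|_{m_{j+1}}\le\E^{Cr}\le\E^{\Gamma_{j+1}}$.

\subsection{The probability of remaining unresolved}

We prove Proposition~\ref{normal}(c). Its hypothesis implies $p\le L_i^{-\nu}$ for $i\le\min\{j,j_0\}$, since $L_{j_0}\le(\log1/\kappa)^{(3/2)^k}$. This settles the stages up to $j_0$, for which $\cD_i=\cD$.

Suppose the bound holds up to some stage $i\ge j_0$, and write $L=L_i$. Each $y\in\cD_{i+1}$ is of at least one of three types.
\begin{itemize}
\item[(i)] There is $y'\in\cD_i$ with $L/2<|y-y'|\le2L^{1.4}$.
\item[(ii)] The set $\cD_i\cap\Lambda_{L/2}(y)\subset\cD_{i-k}$ contains $r_*$ points with mutual distances larger than $L_{i-k}$.
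\item[(iii)] The point $y$ belongs to a failed candidate of stage $i$.
\end{itemize}
Let $F\subset\cD_{i+1}$ consist of $n$ points with mutual distances larger than $L_{i+1}/2$. The witnesses for different points of $F$ are more than $L$ apart. Either at least $0.9n$ points are of type (i), or at least $n/20$ are of type (ii), or at least $n/20$ are of type (iii). By the induction hypothesis and Lemma~\ref{wegner},
\[
\mathbb P(F\subset\cD_{i+1})\le2^n\Big[\big(CL^{1.4d-2\nu}\big)^{0.9n}+\big(CL^dL_{i-k}^{-\nu}\big)^{r_*n/20}+\E^{-Ln/20}\Big].
\]
Since $\nu\ge7d$, $L_{i-k}^{-\nu}=L^{-5d}$ and $4dr_*/20\ge4\nu$, this is at most $L^{-1.5\nu n}=L_{i+1}^{-\nu n}$. \hfill$\square$

\section{Absence of a spectral gap}\label{appD}

\begin{proof}[Proof of Proposition~\ref{nogap}]
The ground state is almost surely unique, so the kernel of its GNS Hamiltonian is one-dimensional. The gap $\Delta$ is the largest constant with
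\[
\omega(A^*\cL_HA)\ge\Delta\big(\omega(A^*A)-|\omega(A)|^2\big)\qquad\text{for all local }A.
\]
By ergodicity it is almost surely constant. Suppose that $\Delta>0$.

The event that $0\in\cD$ and $|z_0|+\kappa\sum_{X\ni0}\|\Xi(X)\|\le\min\{\lambda_0,\Delta/10\}$ has positive probability. Fix all variables except $u=u_0$ in this event, in such a way that for almost every $u$ the ground state $\omega_u$ is unique and has gap $\Delta$. Let $c=a_{0,0}$ and $\varrho(u)=\omega_u(c^*c)$.

Changing $u$ is a bounded perturbation of the GNS Hamiltonian. By perturbation theory for an isolated eigenvalue and by uniqueness, $\varrho$ is Lipschitz on this set of full measure. So it extends to a continuous function on $[0,2]$.

The ground state inequalities for $c$ and $c^*$ give
\[
(1-u)\varrho(u)\le4\lambda_0,\qquad(u-1)(1-\varrho(u))\le4\lambda_0 .
\]
Thus $\varrho(0)<\frac12<\varrho(2)$. On the other hand, $W$ commutes with $c^*c$. So the gap inequality for $A=c^*c$ gives $\Delta\varrho(1-\varrho)\le\|\cL_H(c^*c)\|\le\Delta/5$. Hence $\varrho$ never equals $\frac12$, which contradicts its continuity.
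\end{proof}

\end{document}
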